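\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amssymb,amsthm,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathscr F}
\newcommand{\Lin}{\mathscr L}
\newcommand{\A}{\mathcal A}
\newcommand{\Par}{\mathcal P}
\newcommand{\T}{\mathbb T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bc}{\mathbf c}
\newcommand{\bff}{\mathbf f}
\newcommand{\dd}{\mathfrak d}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Supersonic and transonic steady water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic traveling waves for the two-dimensional free boundary isentropic Euler equations with gravity, at speeds exceeding the speed of sound at the surface. The steady problem is then hyperbolic or of mixed type, and it has small divisors. We prove that, for almost every speed and depth, every linear mode is tangent to a smooth curve of exact smooth solutions. This yields nonlinear acoustic--gravity waves of permanent form that never develop shocks. It also yields Stokes waves beyond the sonic limit, in which a smooth sonic line separates a supersonic surface layer from subsonic water below. The proof solves for the flow and its Mach lines simultaneously by the Nash--Moser method.
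\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A compressible ocean carries two kinds of traveling waves. One is the familiar surface gravity wave. The other consists of the \emph{acoustic--gravity} modes, which are sound waves guided by the free surface and moving horizontally faster than the speed of sound there. These modes enter Longuet-Higgins's theory of microseisms~\cite{LH}, and their interactions with gravity waves have been studied by formal and numerical methods~\cite{KS,KA,YDL}.

The rigorous theory of steady irrotational compressible water waves is recent, and it concerns subsonic flow. Ramadan and Walsh~\cite{RW} constructed periodic waves, solitary waves and fronts at small Mach number. They continued the periodic waves globally, with the approach of a sonic point as one of the ways in which the continuation can end. Hou, Li and Wang~\cite{HLW} construct small subsonic waves in deep water and analyze their spectra, and Du and Yang~\cite{DY} study the crests of subsonic extreme waves. None of these solutions is an acoustic--gravity wave. The explicit Gerstner-type waves of Godin~\cite{God} are of a different nature: they are rotational, and each particle keeps its density.

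In this paper we pass beyond the sonic limit. It is not obvious that there are any smooth waves to be found there. In supersonic flow the horizontal variable is timelike, so a periodic wave is a time-periodic solution of a quasilinear wave equation, and for such equations one expects shocks~\cite{Lax}. In transonic flow, closed boundary value problems tend to be overdetermined~\cite{Mor}. We show that, nevertheless, almost all of the linear theory survives in the full equations.

\subsection{Governing equations}

We use the model of~\cite{RW}, in units where gravity, the density at the surface and the speed of sound at the surface all equal $1$. The pressure is $P(\rho)=(\rho^\gamma-1)/\gamma$ for a fixed $\gamma\ge1$. Let $H=\int_1^\rho P'(s)s^{-1}\,ds$ be the enthalpy and write $\rho=R(H)$. The speed of sound $c$ satisfies
\[
c^2=P'(\rho)=1+(\gamma-1)H,\qquad R'=R/c^2 .
\]
In a frame moving with the wave, the fluid occupies $\mathscr D=\{0<y<h(x)\}$ and has velocity $\nabla\phi$. Bernoulli's law gives
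\[
H=\tfrac12U^2+d-\tfrac12|\nabla\phi|^2-y ,
\]
and the steady Euler equations become
\begin{equation}\label{euler}
\left\{\begin{aligned}
\nabla\cdot\big(R(H)\nabla\phi\big)&=0&&\text{in }\mathscr D,\\
\phi_y=h'\phi_x,\quad H&=0&&\text{on }y=h(x),\\
\phi_y&=0&&\text{on }y=0 .
\end{aligned}\right.
\end{equation}
We require $h$ and $\phi-Ux$ to be $2\pi/k$-periodic in $x$. Thus $U$ is the wave speed and the depth parameter $d$ fixes the Bernoulli constant. The first equation is elliptic where $|\nabla\phi|<c$ and hyperbolic where $|\nabla\phi|>c$.

The \emph{trivial solution} is $\phi=Ux$, $h=d$. For it we write
\[
\rho_0(y)=R(d-y),\qquad c_0^2(y)=1+(\gamma-1)(d-y),\qquad m(y)=U^2/c_0^2(y)-1 .
\]
Our concern is the parameter range $\Par=\{(U,d):U>1,\ d>0\}$. Apart from a curve, it is the union of
\[
\Par_0=\{(U,d)\in\Par:U>c_0(0)\}\qquad\text{and}\qquad\Par_1=\{(U,d)\in\Par:U<c_0(0)\}.
\]
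In $\Par_0$ the trivial flow is \emph{supersonic} throughout. In $\Par_1$, which is empty if $\gamma=1$, it is \emph{transonic}: $m$ has a simple zero in $(0,d)$ and is positive above it.

Linearizing~\eqref{euler} in the direction $\chi(y)\sin kx$ gives
\begin{equation}\label{modes}
(\rho_0\chi')'+k^2\rho_0m\chi=0,\qquad\chi'(0)=0,\qquad\chi'(d)=U^2k^2\chi(d).
\end{equation}
We call $k>0$ a \emph{mode} if~\eqref{modes} has a nonzero solution. Necessarily $\chi(d)\ne0$, and we normalize $\chi(d)=1$. Each $(U,d)\in\Par$ has infinitely many acoustic--gravity modes $k_1<k_2<\cdots$. On an open subset of $\Par_1$ there is also a surface gravity mode $k_0$; see Lemma~\ref{mode lemma}.

\subsection{Statement of results}

\begin{theorem}[Supersonic and transonic periodic waves]\label{main}
Fix $\gamma\ge1$. For almost every $(U,d)\in\Par$, and for every mode $k$ of $(U,d)$, there are $\epsilon_0>0$ and a $C^\infty$ curve
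\[
\mathscr C=\{(\phi^\epsilon,h^\epsilon,U^\epsilon,d^\epsilon,k^\epsilon):|\epsilon|<\epsilon_0\}
\]
of periodic solutions to~\eqref{euler}, with $h^\epsilon\in C^\infty(\mathbb R)$ even and $\phi^\epsilon\in C^\infty(\overline{\mathscr D})$ odd in $x$, having the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Asymptotics)} $(U^\epsilon,d^\epsilon,k^\epsilon)=(U,d,k)+O(\epsilon^2)$, and in every $C^s$ norm
\[
h^\epsilon=d-\epsilon Uk\cos(k^\epsilon x)+O(\epsilon^2),\qquad
\phi^\epsilon=U^\epsilon x+\epsilon\chi(y)\sin(k^\epsilon x)+O(\epsilon^2).
\]
\item \textup{(Supersonic waves)} If $(U,d)\in\Par_0$, then $|\nabla\phi^\epsilon|>c$ throughout $\overline{\mathscr D}$.
\item \textup{(Transonic waves)} If $(U,d)\in\Par_1$, then $\{|\nabla\phi^\epsilon|=c\}$ is a smooth periodic graph inside $\mathscr D$. The flow is supersonic above it and subsonic below it.
\end{enumerate}
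\end{theorem}

\begin{remark}
The conclusion holds at every mode satisfying the explicit conditions \ref{N1}--\ref{N3} of Section~\ref{trivial section}. No restriction is placed on the Mach number $U>1$ or on the strength of the stratification. For $k=k_0$ the solutions are Stokes waves that travel faster than sound travels at their surface. The waves are of small amplitude, and $\epsilon_0$ is not uniform in $(U,d,k)$. Both the speed and the depth are allowed to vary, at order $\epsilon^2$, along $\mathscr C$.
\end{remark}

\begin{remark}
A Mach line leaving the free surface is reflected at the bed or at the sonic line, and then returns. For the waves in Theorem~\ref{main}, this return map is smoothly conjugate to an irrational rotation. Mach lines therefore never focus, which is why no shock forms. The rotation number is constant along $\mathscr C$.
\end{remark}

Let us describe the method and its sources. We parameterize the fluid by a fixed annulus, and we require that in the supersonic region the linearized operator have the principal part of the wave operator or of the Tricomi operator. This is a global version of Cibrario's normal form~\cite{Cib}. By means of Alinhac's good unknown~\cite{Ali}, which is also used in~\cite{RW}, the linearized system becomes triangular up to a quadratic error. Its small divisors are governed by just two numbers: the rotation number and a mean value $a$ of the lower-order terms. We hold both fixed by adjusting the physical parameters, in the spirit of Moser's modifying terms~\cite{Mos}. Hamilton's implicit function theorem~\cite{Ham} then applies with no excision of amplitudes.

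The link between closed hyperbolic problems and circle maps goes back to John~\cite{John} and Arnold~\cite{Arn}. Our estimate for products of two small divisors follows an idea of Berti and Bolle~\cite{BB}. Small divisors for incompressible water waves were treated by Iooss, Plotnikov and Toland~\cite{IPT,IP}. Two lines of work in gas dynamics are close to ours. Temple and Young~\cite{TY} study shock-free time-periodic solutions of the one-dimensional Euler equations with variable entropy, a strictly hyperbolic problem on a fixed interval. Weng, Xin and Yuan~\cite{WXY} construct smooth transonic spiral flows in a fixed annulus, with boundary conditions that admit an energy estimate. Here the boundary is free, and the reflecting boundary conditions produce resonances.

\subsection{Plan of the article}

Section~\ref{prelim section} fixes notation and recalls the Nash--Moser theorem. In Section~\ref{trivial section} we classify the modes and say which are nondegenerate. Section~\ref{construction section} constructs a curve of waves at each nondegenerate mode, treating the supersonic and transonic cases together. Finally, Section~\ref{generic section} shows that almost every trivial solution has only nondegenerate modes.

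\section{Preliminaries}\label{prelim section}

\subsection{Notation}

Let $\T=\mathbb R/2\pi\mathbb Z$, with variable $t$. The words even and odd refer to $t$ and are indicated by subscripts e and o. We write $v_n$ for the coefficient of $e^{int}$ in $v$, $\bar v$ for the average of $v$ over $t$, and $\jb n=1+|n|$. Constants implied by $\lesssim$ are independent of Fourier indices. Repeated indices $i,j,l\in\{1,2\}$ are summed.

\subsection{Nash--Moser theory}

We follow the terminology of Hamilton~\cite{Ham}. Our spaces are finite products of $\mathbb R$ and of complemented subspaces of $C^\infty(M)$, where $M$ is a circle or a closed annulus. They are tame Fr\'echet spaces when graded by the $C^s$ norms $\|\cdot\|_s$, or equivalently by the Sobolev norms. A continuous map is \emph{tame} if locally $\|\F(\bu)\|_s\le C_s(1+\|\bu\|_{s+s_0})$ for a fixed $s_0$. It is \emph{smooth tame} if it is smooth and all of its derivatives are tame.

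Nonlinear differential operators, traces, and compositions of smooth tame maps are smooth tame. If a smooth tame family of linear maps has a tame family of inverses, then the latter is smooth tame~\cite[Theorem II.3.1.1]{Ham}. We also use the following case of~\cite[Theorem III.3.3.1]{Ham}.

\begin{theorem}[Implicit function theorem with quadratic error]\label{hamilton}
Let $\mathscr X,\mathscr Y$ be tame spaces, let $\mathcal O\subset\mathscr X\times\mathbb R^2$ be open, and let $\F\colon\mathcal O\to\mathscr Y$ be smooth tame with $\F(\bu_*,0)=0$. Suppose there are smooth tame maps $\mathscr V(\bu,e)g$, linear in $g$, and $\mathscr Q(\bu,e)\{g_1,g_2\}$, bilinear in $(g_1,g_2)$, such that
\[
D_\bu\F(\bu,e)\,\mathscr V(\bu,e)g=g+\mathscr Q(\bu,e)\{\F(\bu,e),g\}.
\]
Then there is a smooth map $e\mapsto\bu(e)$, defined near $0$, with $(\bu(e),e)\in\mathcal O$ and $\F(\bu(e),e)=0$.
\end{theorem}

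\begin{corollary}\label{ift}
Let $\F$ be smooth tame with $\F(\bu_*,0)=0$. Suppose that near $(\bu_*,0)$
\begin{equation}\label{quadratic}
D_\bu\F(\bu,e)\dot\bu=\Lin(\bu)\dot\bu+\mathscr Q(\bu,e)\{\F(\bu,e),\dot\bu\},\qquad
\Lin(\bu)=\Lin^\sharp(\bu)+\sum_{\alpha=1}^Ny_\alpha(\bu)\,\ell_\alpha(\bu),
\end{equation}
where all the maps are smooth tame, $\mathscr Q$ is bilinear, $y_\alpha(\bu)\in\mathscr Y$, and the $\ell_\alpha(\bu)$ are linear functionals. Assume that $\Lin^\sharp$ has a smooth tame family of inverses and that $\Lin(\bu_*)$ is injective. Then $\Lin(\bu)$ is invertible near $\bu_*$, and near $(\bu_*,0)$ the zero set of $\F$ is the graph of a smooth map $e\mapsto\bu(e)$.
\end{corollary}

\begin{proof}
Put $x_\alpha=(\Lin^\sharp)^{-1}y_\alpha$. Injectivity of $\Lin(\bu_*)$ means that the matrix $M=(\delta_{\alpha\alpha'}+\ell_\alpha x_{\alpha'})$ is invertible at $\bu_*$, and hence nearby. So $\Lin$ has the smooth tame inverse
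\[
\mathscr V=\Big(1-\sum_{\alpha,\alpha'}x_\alpha(M^{-1})_{\alpha\alpha'}\ell_{\alpha'}\Big)(\Lin^\sharp)^{-1}.
\]
If $\bu,\bu'$ are zeros near $\bu_*$ for the same $e$, then $D_\bu\F(\bu,e)=\Lin(\bu)$. Taylor's formula and interpolation give, for some fixed $s$,
\[
\|\bu'-\bu\|_0\le C\|\bu'-\bu\|_s^2\le C'\|\bu'-\bu\|_0\|\bu'-\bu\|_{2s}.
\]
Thus zeros are unique in a small enough neighborhood. Now apply Theorem~\ref{hamilton} in that neighborhood.
\end{proof}

\section{Trivial solutions and their modes}\label{trivial section}

\subsection{The dispersion relation}

Let $\chi$ be a nonzero solution of the first two equations in~\eqref{modes}. Where $\chi(d)\ne0$, set
\[
D(U,d,k)=\chi'(d)/\chi(d)-U^2k^2 .
\]
Write $\rho_b=\rho_0(0)$ and $\mathcal G=\{(U,d)\in\Par:U^2<P(\rho_b)/\rho_b\}$. This set is connected, because $P(\rho_b)/\rho_b$ increases with $d$.

\begin{lemma}[Modes]\label{mode lemma}
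The modes are real-analytic functions $k_1<k_2<\cdots$ on $\Par$, together with a real-analytic function $k_0<k_1$ that is defined precisely on $\mathcal G\subset\Par_1$. At each mode, $\partial_kD\ne0$.
\end{lemma}

\begin{proof}
Let $\mathsf E_0(s)<\mathsf E_1(s)<\cdots$ be the eigenvalues, relative to $L^2(0,d)$, of the form
\[
\int_0^d\rho_0(\chi'^2-sm\chi^2)\,dy-sU^2\chi(d)^2,\qquad\chi\in H^1(0,d).
\]
They are simple and analytic in $(s,U,d)$, and $k$ is a mode exactly when some $\mathsf E_j(k^2)=0$. At such a zero $\chi$ is not constant, so
\[
\mathsf E_j'(s)=-s^{-1}\int\rho_0\chi'^2\Big/\int\chi^2<0 .
\]
Hence each $\mathsf E_j$ has at most one positive zero, and this zero is analytic in $(U,d)$. Since $m>0$ near $y=d$, we have $\mathsf E_j(s)\to-\infty$ as $s\to\infty$. For $j\ge1$, $\mathsf E_j(0)>0$, so the zero exists. The function $\mathsf E_0$ is concave with $\mathsf E_0(0)=0$, and it has a positive zero exactly when $\mathsf E_0'(0)>0$. Using $\rho_0'=-\rho_0/c_0^2$, this condition reads
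\[
0>\int_0^d\rho_0m\,dy+U^2=U^2\rho_b-P(\rho_b),
\]
which forces $m<0$ somewhere. Lastly, Green's identity gives $\partial_kD=-2k^{-1}\int\rho_0\chi'^2\,dy$ at a mode.
\end{proof}

\subsection{Nondegenerate modes}

Let $(U,d)\in\Par_\nu$, where $\nu\in\{0,1\}$, and let $k>0$. Put $y_c=0$ if $\nu=0$, and let $y_c$ be the zero of $m$ if $\nu=1$. Define
\[
T=\int_{y_c}^d\sqrt m\,dy,\qquad\omega=kT,\qquad\Omega=(1+\tfrac\nu2)\omega,\qquad K(z)=\Omega^2z^\nu .
\]
The relation $z^{1+\nu/2}=T^{-1}\int_{y_c}^y\sqrt m$ defines an increasing analytic change of variables $y=Y(z)$ from an interval $I=[z_0,1]$ onto $[0,d]$. When $\nu=1$ it extends through $z=0$ because the zero of $m$ is simple. We have $z_0=0$ if $\nu=0$, $z_0<0$ if $\nu=1$, and
\begin{equation}\label{langer}
k^2m(Y)\,Y'^2=K\qquad\text{on }I .
\end{equation}
Set
\begin{equation}\label{trivial coefficients}
\mu=\frac{\rho_0(Y)}{kY'},\qquad r=\frac{\mu'}{2\mu},\qquad V=r'+r^2,\qquad\beta=\frac1{k^2U^2Y'(1)} .
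\end{equation}
With $v=\mu^{1/2}\chi(Y)$, problem~\eqref{modes} for the wave number $nk$ becomes
\begin{equation}\label{liouville}
v''+n^2Kv=Vv,\qquad(v'-rv)(z_0)=0,\qquad n^2v(1)=\beta\,(v'-rv)(1).
\end{equation}
The number that controls~\eqref{liouville} at second order as $n\to\infty$ is
\begin{equation}\label{def a}
a=\frac12\int_0^1Vz^{-\nu/2}\,dz+(1-\nu)\,r(0)+\frac{5\nu}{48}+\Omega^2\beta .
\end{equation}
Since $\Omega^2\beta=m(d)Y'(1)/U^2$, it is an analytic function of $(U,d)\in\Par_\nu$ alone. Let $\Theta_n=n\omega-\nu\pi/4$. We call a mode $k=k_j(U,d)$ \emph{nondegenerate} if:
\begin{enumerate}[label=\rm(N\arabic*)]
\item\label{N1} $nk$ is not a mode for any integer $n\ge2$;
\item\label{N2} $\inf_{n\ge1}n^2|\sin n\omega|>0$, and $|n\Omega\cos\Theta_n+a\sin\Theta_n|\ge n^{-1/4}$ for all large $n$;
\item\label{N3} the map $(U,d)\mapsto(k_jT,a)$ has nonzero Jacobian at $(U,d)$.
\end{enumerate}
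As $\partial_kD\ne0$, condition \ref{N3} says that $(U,d,k)\mapsto(\omega,a,D)$ is a local diffeomorphism.

\section{Supersonic and transonic periodic waves}\label{construction section}

This section is devoted to the following result.

\begin{theorem}[Bifurcation at a nondegenerate mode]\label{local theorem}
The conclusions of Theorem~\ref{main} hold at every nondegenerate mode of every $(U,d)\in\Par_0\cup\Par_1$.
\end{theorem}

Fix such a point $p_*=(U_*,d_*,k_*)$. From now on $\nu$, $I$, $\omega$, $\Omega$, $K$ and $\Theta_n$ keep their values at $p_*$. Other quantities carry a star when evaluated there.

\subsection{Characteristic reformulation}

Let
\[
\A=\T\times I,\qquad\A_+=\T\times[0,1],\qquad\Gamma_0=\{z=z_0\},\qquad\Gamma_1=\{z=1\},
\]
and $(\partial_1,\partial_2)=(\partial_t,\partial_z)$. If $\nu=1$, let $E\colon C^\infty(\A_+)\to C^\infty(\A)$ be Seeley's extension operator~\cite{See} in the variable $z$, cut off so that $Eg=0$ near $\Gamma_0$. It is bounded in each $C^s$, and it commutes with translations and reflections in $t$. If $\nu=0$, let $E$ be the identity.

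Our unknown is
\[
\bu=(\mathsf x,\mathsf y,u,U,d,k,\lambda)\in\mathscr X:=C^\infty_{\rm o}(\A_+)\times C^\infty_{\rm e}(\A_+)\times C^\infty_{\rm o}(\A)\times\mathbb R^4,
\]
where for $\nu=0$ we also require $\mathsf y=0$ on $\Gamma_0$. We work near $\bu_*=(0,0,0,p_*,0)$. The unknown determines a parameterization $X$ of the fluid and a potential $\varphi=\phi\circ X$ by
\[
X=(x,y)=\big(k^{-1}(t+E\mathsf x),\ Y_*(z)+E\mathsf y\big),\qquad\varphi=Ux+u .
\]
Let $J=\det DX$ and $(\mathsf g^{ij})=DX^{-1}DX^{-T}$, and define
\begin{gather*}
q^i=\mathsf g^{ij}\partial_j\varphi,\qquad H=\tfrac12U^2+d-\tfrac12q^i\partial_i\varphi-y,\qquad G=H-\lambda\cos kx,\\
F^i=JR(H)q^i,\qquad A^{ij}=JR(H)\big(\mathsf g^{ij}-c^{-2}q^iq^j\big),\qquad\mu=A^{22}.
\end{gather*}
Here $F$ is the mass flux and $A$ is the coefficient matrix of the linearized equation. The number $\lambda$ is an auxiliary surface forcing that will be removed at the end. We fix the parameterization by requiring the vanishing on $\A_+$ of
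\[
\mathcal C=(\mathcal C_1,\mathcal C_2)=\big(A^{12}/\mu,\ A^{11}/\mu+K\big)\big|_{\A_+}.
\]
This says that the Mach lines are the curves $t\pm\omega z^{1+\nu/2}=\text{const}$. No such condition is imposed in the subsonic region.

We also need the lower-order coefficients of the linearized problem. Define
\begin{equation}\label{def B}
\hat A=\frac A\mu-\begin{pmatrix}E\mathcal C_2&E\mathcal C_1\\E\mathcal C_1&0\end{pmatrix}=:\begin{pmatrix}-K&0\\0&1\end{pmatrix}+B .
\end{equation}
Then $B$ is symmetric, $B^{22}=0$, and $B=0$ on $\A_+$. Further let
\begin{gather*}
V=\mu^{-1/2}\partial_i(\hat A^{ij}\partial_j\mu^{1/2})\ \text{ in }\A,\qquad r_0=\mu^{-1/2}\hat A^{2j}\partial_j\mu^{1/2}\ \text{ on }\Gamma_0,\\
r=\frac{\mu_z}{2\mu},\qquad r_1=\frac{\mu_t}{2\mu},\qquad\beta=-\frac{\mu G_z}{q^1F^1}\quad\text{on }\Gamma_1 .
\end{gather*}
Collect these as $\bc=\bc(\bu)=(B,V,r_0,r,r_1,\beta)$. The entries $B^{12}$ and $r_1$ are odd and the rest are even. By~\eqref{langer}, at $\bu_*$ we have $\mathcal C=0$, $B=0$ and $r_1=0$, and the other entries agree with~\eqref{trivial coefficients}. In analogy with~\eqref{def a}, set
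\[
\mathfrak a(\bc)=\frac12\int_0^1\bar Vz^{-\nu/2}\,dz+(1-\nu)\,\bar r_0+\frac{5\nu}{48}+\Omega^2\bar\beta .
\]

\subsection{Abstract operator equation}

With two parameters $(\epsilon,\tau)$, define
\begin{multline*}
\F(\bu;\epsilon,\tau)=\Big(\partial_iF^i,\ F^2|_{\Gamma_0},\ F^2|_{\Gamma_1},\ G|_{\Gamma_1},\ \mathcal C,\\
\mathfrak a(\bc(\bu))-a_*,\ \ D(U,d,k)-\tau,\ \ \frac1\pi\int_\T u(t,1)\sin t\,dt-\epsilon\Big).
\end{multline*}
This is a smooth tame map into
\[
\mathscr Y=C^\infty_{\rm o}(\A)\times C^\infty_{\rm o}(\T)\times C^\infty_{\rm o}(\T)\times C^\infty_{\rm e}(\T)\times\big(C^\infty_{\rm o}(\A_+)\times C^\infty_{\rm e}(\A_+)\big)\times\mathbb R^3,
\]
and $\F(\bu_*;0,0)=0$.

\begin{lemma}[Equivalence]\label{equivalence}
If $\bu$ is near $\bu_*$, $\F(\bu;\epsilon,\tau)=0$ and $\lambda=0$, then $\phi=\varphi\circ X^{-1}$ is a smooth periodic solution of~\eqref{euler} that satisfies \textup{(b)} or \textup{(c)} of Theorem~\ref{main}.
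\end{lemma}

\begin{proof}
The map $X$ is $C^1$-close to $(t/k,Y_*(z))$, and $y=0$ on $\Gamma_0$. So it is a diffeomorphism of $\mathbb R\times I$ onto a region $\{0\le y\le h(x)\}$. The first four components of $\F=0$ are the pullback of~\eqref{euler}. Moreover,
\[
\det A=R(H)^2\big(1-|\nabla\phi|^2/c^2\big),
\]
and $\det A=-\mu^2K$ on $\A_+$. If $\nu=1$, then $\det A$ is $C^1$-close to $-\mu_*^2\Omega^2z$ on $\A$ and vanishes on $z=0$. It is therefore positive for $z<0$.
\end{proof}

\subsection{Good unknowns}

Consider a variation $\dot\bu$ that leaves the four scalars $(U,d,k,\lambda)$ fixed. Define a vector field $Z=(Z^1,Z^2)=(\xi,\zeta)$ and a function $w$ on $\A$ by
\[
\dot X=DX\,Z,\qquad w=\dot\varphi-Z^i\partial_i\varphi .
\]
Then $\xi$ and $w$ are odd, $\zeta$ is even, and $\zeta=0$ on $\Gamma_0$. Conversely, $Z|_{\A_+}$ determines $(\dot{\mathsf x},\dot{\mathsf y})$, and hence $Z$ on all of $\A$. So $(\dot{\mathsf x},\dot{\mathsf y},\dot u)\mapsto(Z|_{\A_+},w)$ is an isomorphism which, with its inverse, is smooth tame in $\bu$. We also put
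\[
v=\mu^{1/2}w,\qquad\sigma=-\mu^{-1/2}F^1\zeta\big|_{\Gamma_1},
\]
and introduce the operators
\[
\mathscr M(\bc)(v,\sigma)=\begin{pmatrix}
v_{zz}-Kv_{tt}+\partial_i(B^{ij}\partial_jv)-Vv\\
(v_z+B^{12}v_t-r_0v)|_{\Gamma_0}\\
(v_z-rv)|_{\Gamma_1}+\sigma_t+r_1\sigma\\
(v_t-r_1v)|_{\Gamma_1}-\beta\sigma
\end{pmatrix},\qquad
\mathscr BZ=\begin{pmatrix}\xi_z-K\zeta_t\\K'\zeta+2K(\zeta_z-\xi_t)\end{pmatrix}.
\]
Let $\tilde\bc$ be $\bc$ with $\beta$ replaced by $\beta-\Omega^{-2}(\mathfrak a(\bc)-a_*)$. Then $\mathfrak a(\tilde\bc)=a_*$ for every $\bu$.

\begin{lemma}[Good unknowns]\label{good}
For variations with the four scalars fixed, the first five components of $D_\bu\F\,\dot\bu$ equal
\begin{equation}\label{reduced}
\Big(\operatorname{diag}\big(\mu^{1/2},\mu^{1/2},\mu^{1/2},-q^1\mu^{-1/2}\big)\,\mathscr M(\tilde\bc)(v,\sigma),\ \ -\mathscr BZ+\mathscr Sw\Big),
\end{equation}
up to a smooth tame error that is bilinear in $\F$ and $\dot\bu$. Here $\mathscr S$ is a first-order differential operator whose coefficients are smooth tame in $\bu$.
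\end{lemma}

\begin{proof}
The variation is the sum of the change $w$ in the potential at a fixed physical point and the reparameterization generated by $Z$. Under reparameterization $G$ is a scalar, $F$ is a vector density, and $A$ is a tensor density. Therefore
\begin{align*}
\dot G&=-q^i\partial_iw+Z^i\partial_iG,\\
\dot F^i&=A^{ij}\partial_jw+\partial_j(Z^jF^i)-F^j\partial_jZ^i,\\
\dot A^{ij}&=\partial_l(Z^lA^{ij})-A^{lj}\partial_lZ^i-A^{il}\partial_lZ^j+(\text{terms linear in }\nabla w).
\end{align*}
It follows that
\begin{align*}
\partial_i\dot F^i&=\partial_i(A^{ij}\partial_jw)+\big[\partial_j(Z^j\partial_iF^i)\big],\\
\dot F^2&=A^{2j}\partial_jw-\partial_t(F^1\zeta)+\big[\partial_t(\xi F^2)+\zeta\,\partial_iF^i\big],\\
\dot G&=-q^1w_t+G_z\zeta+\big[\xi G_t-F^2w_z/(JR)\big].
\end{align*}
On the sets where these expressions enter $\F$, the bracketed terms are errors of the stated kind. By~\eqref{def B}, so is the effect of replacing $A$ by $\mu\hat A$. After this replacement, substitute $w=\mu^{-1/2}v$ and $F^1\zeta=-\mu^{1/2}\sigma$, and use
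\[
\mu\hat A^{ij}\partial_jw=\mu^{1/2}\hat A^{ij}\partial_jv-v\,\hat A^{ij}\partial_j\mu^{1/2}.
\]
This gives the first entry of~\eqref{reduced} with $\bc$ in place of $\tilde\bc$. The difference between the two is a multiple of $(\mathfrak a(\bc)-a_*)\sigma$, which is again such an error.

Finally, the part of the variation of $M=A/\mu$ that is due to $Z$ is
\[
Z^l\partial_lM^{ij}-M^{lj}\partial_lZ^i-M^{il}\partial_lZ^j+2M^{ij}M^{2l}\partial_l\zeta .
\]
For $M=\operatorname{diag}(-K,1)$, its $12$ and $11$ entries form $-\mathscr BZ$. Every other term contains a factor of $\mathcal C$ or $\nabla\mathcal C$.
\end{proof}

The operator~\eqref{reduced} is triangular. One first finds $w$ and $\zeta|_{\Gamma_1}$ by inverting $\mathscr M$, and then finds $Z$ by inverting $\mathscr B$.

\subsection{Linear a priori estimates}

We begin with $\mathscr B$. It does not depend on $\bu$, so any polynomial loss is acceptable.

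\begin{lemma}[Mach lines]\label{gauge}
Let $g_1\in C^\infty_{\rm o}(\A_+)$, $g_2\in C^\infty_{\rm e}(\A_+)$ and $g_3\in C^\infty_{\rm e}(\T)$. There are a unique $\vartheta\in\mathbb R$ and a unique smooth $Z=(\xi,\zeta)$ on $\A_+$, with $\xi$ odd, $\zeta$ even, and $\zeta|_{z=0}=0$ if $\nu=0$, such that
\[
\mathscr BZ+\vartheta\,(0,z^\nu)=(g_1,g_2),\qquad\zeta|_{\Gamma_1}=g_3 .
\]
The solution operator is tame.
\end{lemma}

\begin{proof}
First take $\vartheta=0$, ignore $g_3$, and prescribe $\xi|_{z=0}$. Put $\Xi=\int_0^z\xi_t\,dz$. The equations are equivalent to
\begin{equation}\label{gauge volterra}
\xi=\xi|_{z=0}+\int_0^z(K\zeta_t+g_1)\,dz,\qquad
\zeta=\Xi+\begin{cases}\int_0^zg_2/(2\Omega^2)\,dz,&\nu=0,\\ \mathcal M(g_2/\Omega^2-\Xi),&\nu=1.\end{cases}
\end{equation}
Here $\mathcal Mg(z)=\int_0^1g(s^2z)\,ds$ is the inverse of $1+2z\partial_z$, and it is bounded on each $C^j[0,1]$. For each Fourier mode,~\eqref{gauge volterra} is a Volterra system, so it has a unique smooth solution. Moreover,
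\[
(\partial_z\mp\sqrt K\,\partial_t)(\xi\pm\sqrt K\,\zeta)=g_1\pm g_2/(2\sqrt K),
\]
and $K^{-1/2}$ is integrable. Writing $g=(g_1,g_2)$, we obtain $\|\xi_n\|_{C^0}\lesssim|\xi_n(0)|+\|g_n\|_{C^0}$. Then~\eqref{gauge volterra} gives
\[
\|Z_n\|_{C^0}\lesssim\jb n\big(|\xi_n(0)|+\|g_n\|_{C^0}\big),\qquad
\|Z_n\|_{C^j}\le C_j\big(\jb n\|Z_n\|_{C^{j-1}}+\|g_n\|_{C^j}\big).
\]
Hence this Cauchy problem has a tame solution operator.

The homogeneous solution with $\xi|_{z=0}=\sin nt$ is
\[
\xi=\cos(n\omega z^{1+\nu/2})\sin nt,\qquad\zeta=K^{-1/2}\sin(n\omega z^{1+\nu/2})\cos nt .
\]
So the $n$-th mode of the condition on $\Gamma_1$ is met by a unique choice of $\xi|_{z=0}$. This costs a division by $\sin n\omega$, which loses two derivatives by \ref{N2}. The zero mode is met by a unique choice of $\vartheta$, since $\mathscr B(0,z)=(2+\nu)\Omega^2(0,z^\nu)$.
\end{proof}

The operator $\mathscr M$ requires sharp estimates. We first treat the ordinary differential equation obtained by averaging its coefficients. Let
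\[
\varpi(z)=|z|^{-\nu/4},\qquad\Phi_n(z)=\tfrac23|n|\Omega\max(-z,0)^{3/2},
\]
and note that $\varpi\in L^2(I)$. If $\nu=0$, then $\varpi=1$ and $\Phi_n=0$ on $I$.

\begin{lemma}[High frequencies]\label{ode}
For $\bc$ in a bounded subset of $C^1$ and $n$ large, the equation $v''+n^2Kv=\bar Vv$ has solutions $\psi_n,\tilde\psi_n$ with Wronskian $\mathcal W_n=\psi_n\tilde\psi_n'-\psi_n'\tilde\psi_n=n\Omega+O(1)$ such that $\psi_n'(z_0)=\bar r_0\psi_n(z_0)$ and
\begin{equation}\label{psi bounds}
|\psi_n|+n^{-1}|\psi_n'|\lesssim\varpi e^{-\Phi_n},\qquad|\tilde\psi_n|+n^{-1}|\tilde\psi_n'|\lesssim\varpi e^{\Phi_n}.
\end{equation}
With $\mathscr T_nv=nv(1)-n^{-1}\bar\beta\,(v'-\bar rv)(1)$, we have
\begin{equation}\label{divisor}
\Omega\,\mathscr T_n\psi_n=\big(1+O(n^{-1})\big)\big(n\Omega\cos\Theta_n+\mathfrak a(\bc)\sin\Theta_n\big)+O(n^{-1/3}).
\end{equation}
\end{lemma}

\begin{proof}
Put $N=n\Omega$. If $\nu=0$, let $e_1=\cos Nz$ and $e_2=\sin Nz$. If $\nu=1$, let
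\[
e_1=\sqrt\pi N^{1/6}\operatorname{Ai}(-N^{2/3}z),\qquad e_2=-\sqrt\pi N^{1/6}\operatorname{Bi}(-N^{2/3}z).
\]
These solve the equation with $\bar V=0$ and have Wronskian $N$. By the Airy asymptotics~\cite[\S9.7]{NIST}, $e_1$ and $e_2$ obey the first and second bounds in~\eqref{psi bounds}, respectively, and
\[
e_1(1)=\cos\Theta_n+\frac{5\nu}{48N}\sin\Theta_n+O(N^{-2}),\quad e_2(1)=\sin\Theta_n+O(N^{-1}),\quad e_1'(1)=-N\sin\Theta_n+O(1).
\]
Choose $\alpha_n$ so that $e_1+\alpha_ne_2$ satisfies the condition at $z_0$. Then $\alpha_n=\bar r_0/N$ if $\nu=0$, and $|\alpha_n|\lesssim e^{-2\Phi_n(z_0)}$ if $\nu=1$. Define $\psi_n$ by
\begin{equation}\label{volterra}
\psi_n(z)=e_1(z)+\alpha_ne_2(z)+\frac1N\int_{z_0}^z\big(e_2(z)e_1(s)-e_1(z)e_2(s)\big)\bar V(s)\psi_n(s)\,ds .
\end{equation}
Define $\tilde\psi_n$ in the same way, with leading term $e_2$ and with the integral starting at $1$. Since $\Phi_n$ is nonincreasing and $\varpi^2$ is integrable, the two integral operators have norm $O(N^{-1})$ in the sup norms with weights $\varpi e^{-\Phi_n}$ and $\varpi e^{\Phi_n}$, respectively. This gives~\eqref{psi bounds}. Evaluating at $z=1$ gives the Wronskian and $\psi_n'(1)=-N\sin\Theta_n+O(1)$.

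Next we claim that
\[
\int_I\bar Ve_1^2\,dz=\frac12\int_0^1\bar Vz^{-\nu/2}\,dz+O(N^{-1/3}).
\]
For $\nu=0$, integrate by parts. For $\nu=1$, the region $z<N^{-2/3}$ contributes $O(N^{-1/3})$ to each side. On the rest of $I$,
\[
e_1^2=\tfrac12z^{-1/2}\big(1+\sin(\tfrac43Nz^{3/2})\big)+O(N^{-1}z^{-2}),
\]
and one integration by parts bounds the oscillatory term by $O(N^{-1/3})$. The claim follows.

Also $\int e_2\bar V\psi_n=O(1)$ and $\int e_1\bar V(\psi_n-e_1)=O(N^{-1})$. Hence~\eqref{volterra} yields
\[
\psi_n(1)=\big(1+O(N^{-1})\big)\cos\Theta_n+N^{-1}\big(\mathfrak a(\bc)-\Omega^2\bar\beta\big)\sin\Theta_n+O(N^{-4/3}),
\]
which implies~\eqref{divisor}.
\end{proof}

Call a smooth $\bc$ \emph{admissible} if its entries have the parities listed above, $B$ is symmetric with $B^{22}=0$, $B=0$ on $\A_+$, and $\mathfrak a(\bc)=a_*$. The operator $\mathscr M(\bc_*)$ has a kernel, coming from the mode $k_*$. To remove it, let $\Pi$ be the projection onto $\cos t$ and set
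\[
\mathscr M^\sharp(\bc)(v,\sigma)=\mathscr M(\bc)(v,\sigma)-(0,0,0,\Pi\sigma).
\]

\begin{proposition}[Small divisor estimate]\label{small divisors}
There are $\delta>0$ and $s_0$ with the following property. If $\bc$ is admissible and $\|\bc-\bc_*\|_9<\delta$, then for all smooth $\bff=(f,f_0,f_1,f_2)$ with $f,f_0,f_1$ odd and $f_2$ even, the equation $\mathscr M^\sharp(\bc)(v,\sigma)=\bff$ has a unique smooth solution with $v$ odd and $\sigma$ even. It satisfies
\[
\|(v,\sigma)\|_s\le C_s\big(\|\bff\|_{s+s_0}+\|\bc\|_{s+s_0}\|\bff\|_{s_0}\big)\qquad\text{for all }s\ge0 .
\]
\end{proposition}

\begin{proof}
By \ref{N2} and~\eqref{divisor}, we can fix $N_0\ge2$, independent of $\delta\le1$, so that
\[
\dd_n:=|n\Omega\cos\Theta_n+a_*\sin\Theta_n|\ge n^{-1/4}\quad\text{and}\quad|\mathscr T_n\psi_n|\gtrsim\dd_n\qquad\text{for }n\ge N_0 .
\]
Put $\dd_n=1$ for $0\le n<N_0$, and $\dd_{-n}=\dd_n$. Then $\jb n^{-1/4}\le\dd_n\lesssim\jb n$.

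For data $\bff$ belonging to a single Fourier mode $n$, define
\begin{align*}
|\bff|&=\int_I\varpi|f|\,dz+|f_0|+|f_1|+|f_2|,\\
[\bff]_n&=\int_I\varpi e^{-\Phi_n}|f|\,dz+e^{-\Phi_n(z_0)}|f_0|+|f_1|+|f_2|,\\
\|\bff\|_{(n)}&=\jb n^{-1/2}|\bff|+\dd_n^{-1/2}[\bff]_n .
\end{align*}
When $\nu=1$ we also measure solutions in the subsonic region by
\[
\mathcal E_n(v)=\int_{z_0}^0z^2\big(|n||v'|+n^2|v|\big)\,dz+|n||v(z_0)| .
\]
When $\nu=0$ we set $\mathcal E_n=0$.

\medskip\noindent\emph{Step 1: the averaged problem.}
Let $\mathscr M_0$ be $\mathscr M^\sharp$ with $B$ and $r_1$ replaced by $0$ and the other coefficients replaced by their averages in $t$. It acts on each Fourier mode separately. We claim that it is invertible on mode $n$, with
\begin{equation}\label{mode estimate}
\sup_I\frac{|v|+\jb n^{-1}|v'|}{\varpi}+|\sigma|\lesssim\dd_n^{-1/2}\|\bff\|_{(n)},\qquad\mathcal E_n(v)\lesssim\jb n^{1/2}\|\bff\|_{(n)} .
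\end{equation}

For $n=0$, parity leaves only the equation $-\bar\beta\sigma=f_2$. For $2\le|n|<N_0$ and $\bc=\bc_*$, eliminating $\sigma$ from the homogeneous problem gives~\eqref{liouville}, which has only the zero solution by \ref{N1}. For $|n|=1$ it gives~\eqref{liouville} with $\beta_*+1$ in place of $\beta_*$. This too has only the zero solution, since the solution of~\eqref{liouville} itself has $(v'-rv)(1)\ne0$. So the claim holds for these finitely many $n$ once $\delta$ is small.

Let $n\ge N_0$; negative $n$ follow by conjugation. The function
\[
v^0(z)=\frac1{\mathcal W_n}\Big[\tilde\psi_n(z)\Big(f_0\psi_n(z_0)+\int_{z_0}^z\psi_nf\Big)+\psi_n(z)\int_z^1\tilde\psi_nf\Big]
\]
satisfies the first two equations. By~\eqref{psi bounds},
\[
n|v^0(z)|+|(v^0)'(z)|\lesssim\varpi(z)\int_Ie^{-|\Phi_n(z)-\Phi_n(s)|}\,d\mathsf m(s),\qquad d\mathsf m=\varpi|f|\,ds+|f_0|\delta_{z_0},
\]
and $|\mathscr T_nv^0|\lesssim[\bff]_n$. For $z<0$ we have $nz^2\varpi\lesssim|\Phi_n'|$, and $\int|\Phi_n'(z)|e^{-|\Phi_n(z)-\Phi_n(s)|}\,dz\le2$. Hence $\mathcal E_n(v^0)\lesssim|\bff|$.

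The two conditions on $\Gamma_1$ are equivalent to
\[
in\sigma=f_1-(v'-\bar rv)(1),\qquad\mathscr T_nv=-if_2-\bar\beta f_1/n .
\]
So the solution is $v=v^0+C\psi_n$ with $|C|\lesssim\dd_n^{-1}[\bff]_n\le\dd_n^{-1/2}\|\bff\|_{(n)}$. The first bound in~\eqref{mode estimate} follows because $n^{-1}|\bff|\le n^{-1/2}\|\bff\|_{(n)}$ and $\dd_n\lesssim n$. The second follows because $\dd_n^{-1/2}\le n^{1/8}$ and
\[
\mathcal E_n(\psi_n)\lesssim1+n^2\int_{z_0}^0|z|^{7/4}e^{-\Phi_n}\,dz\lesssim n^{1/6}.
\]

\medskip\noindent\emph{Step 2: separation of the small divisors.}
We claim that
\begin{equation}\label{separation}
\dd_n\dd_{n'}\gtrsim|n-n'|^{-2}\qquad\text{for }n\ne n' .
\end{equation}
Let $l=|n-n'|$ and $L=\max(|n|,|n'|)$, and let $C_0$ be a large constant. If $L\le C_0l^4$, then $\dd_n\dd_{n'}\gtrsim L^{-1/2}\gtrsim l^{-2}$. Otherwise $n$ and $n'$ have the same sign, and their moduli are comparable to $L$ and at least $N_0$. By \ref{N2},
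\[
l^{-2}\lesssim|\sin l\omega|\le|\cos\Theta_{|n|}|+|\cos\Theta_{|n'|}|\lesssim(\dd_n+\dd_{n'}+1)/L .
\]
For $C_0$ large this gives $\max(\dd_n,\dd_{n'})\gtrsim L^{1/2}$, and so $\dd_n\dd_{n'}\gtrsim L^{1/4}$.

\medskip\noindent\emph{Step 3: a Neumann series.}
Let $\mathscr R=(\mathscr M^\sharp-\mathscr M_0)\mathscr M_0^{-1}$, and let $\mathscr R_{nn'}$ be its block from mode $n'$ to mode $n$. Put $\varepsilon_l=\jb l\,\|(\bc-\bc_*)_l\|_{C^5(I)}$. We show that
\begin{equation}\label{blocks}
\|\mathscr R_{nn'}\bff\|_{(n)}\lesssim\jb{n-n'}\,\varepsilon_{n-n'}\,\|\bff\|_{(n')} .
\end{equation}

The terms of $\mathscr M^\sharp-\mathscr M_0$ not involving $B$ are multiplications of $v$, its traces, or $\sigma$ by functions of mean zero. They contribute only when $n\ne n'$. By~\eqref{mode estimate} and $\varpi^2\in L^1$, their output $\bff'$ satisfies $|\bff'|\lesssim\varepsilon_{n-n'}\dd_{n'}^{-1/2}\|\bff\|_{(n')}$. Since $\|\bff'\|_{(n)}\lesssim\dd_n^{-1/2}|\bff'|$, estimate~\eqref{separation} gives~\eqref{blocks} for these terms.

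The terms involving $B$ occur only for $\nu=1$. As $B$ vanishes for $z\ge0$, the $l$-th Fourier coefficients of $B$ and $\nabla B$ are $O(\varepsilon_lz^4)$. No term contains $v_{zz}$, because $B^{22}=0$. Using $|z|^{3/2}e^{-\Phi_n}\lesssim\jb n^{-1}$ for $z<0$, we find that their output $\bff''$ satisfies
\[
|\bff''|+\jb n\,[\bff'']_n\lesssim\varepsilon_{n-n'}\mathcal E_{n'}(v)\lesssim\varepsilon_{n-n'}\jb{n'}^{1/2}\|\bff\|_{(n')} .
\]
Hence $\|\bff''\|_{(n)}\lesssim\varepsilon_{n-n'}\jb n^{-1/2}\jb{n'}^{1/2}\|\bff\|_{(n')}$, and~\eqref{blocks} follows.

Now let $\mathcal N_s(\bff)=\sum_n\jb n^s\|\bff_n\|_{(n)}$. We have $\sum_l\jb l^{s+1}\varepsilon_l\le C_s\|\bc-\bc_*\|_{s+9}$ and $\jb n^s\le2\jb{n'}^s+C_s\jb{n-n'}^s$. Thus, for a small $\delta$ independent of $s$,
\[
\mathcal N_0(\mathscr R\bff)\le\tfrac14\mathcal N_0(\bff),\qquad
\mathcal N_s(\mathscr R\bff)\le\tfrac12\mathcal N_s(\bff)+C_s\|\bc\|_{s+9}\,\mathcal N_0(\bff).
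\]
The operator $\mathscr R$ preserves the parities. So $1+\mathscr R$ is invertible by its Neumann series, and
\[
\mathcal N_s\big((1+\mathscr R)^{-1}\bff\big)\le2\mathcal N_s(\bff)+C_s\|\bc\|_{s+9}\,\mathcal N_0(\bff).
\]
The unique solution is $(v,\sigma)=\mathscr M_0^{-1}(1+\mathscr R)^{-1}\bff$. Since $\varpi\in L^2$, estimate~\eqref{mode estimate} gives bounds of the asserted form for $\partial_t^sv$, $\partial_t^{s-1}v_z$ and $\partial_t^s\sigma$ in $L^2$.

\medskip\noindent\emph{Step 4: normal derivatives.}
The coefficient of $v_{zz}$ in the interior equation is $1$. The equation therefore expresses $\partial_z^j\partial_t^{s-j}v$, for $j\ge2$, through derivatives containing at most $j-1$ factors of $\partial_z$. By induction on $j$ and the usual interpolation inequality for products, $v$ is smooth and
\[
\|v\|_{H^s}\le C_s\big(\|\partial_t^sv\|_{L^2}+\|\partial_t^{s-1}v_z\|_{L^2}+\|f\|_{H^s}+\|v\|_{H^{s-1}}+\|\bc\|_{s+1}\|v\|_{L^2}\big).
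\]
Induction on $s$ and the Sobolev embedding finish the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{local theorem}}

We apply Corollary~\ref{ift} with $e=(\epsilon,\tau)$.

\medskip\noindent\emph{Invertibility modulo finite rank.}
Let $\Lin(\bu)$ be $D_\bu\F$ with the error terms of Lemma~\ref{good} deleted. The derivatives with respect to the four scalars, and the derivatives of the three scalar components of $\F$, are kept exactly. Then the first identity in~\eqref{quadratic} holds.

Define $\Lin^\sharp(\bu)$ as follows. On $(\dot{\mathsf x},\dot{\mathsf y},\dot u)$ it acts by~\eqref{reduced}, with $\mathscr M^\sharp$ in place of $\mathscr M$. The variable $\dot k$ contributes only the term $-\dot k\,(0,z^\nu)$ to the fifth component. The three scalar components are $(\dot U,\dot d,\dot\lambda)$. Then $\Lin-\Lin^\sharp$ has finite rank and is of the form required in~\eqref{quadratic}.

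The coefficients $\tilde\bc(\bu)$ are admissible. So Proposition~\ref{small divisors}, followed by Lemma~\ref{gauge}, inverts $\Lin^\sharp(\bu)$ with tame estimates for all $\bu$ near $\bu_*$. The inverse is continuous in $\bu$ by the resolvent identity, and hence it is smooth tame.

\medskip\noindent\emph{Injectivity at $\bu_*$.}
The operator $\Lin(\bu_*)=D_\bu\F(\bu_*;0,0)$ decouples into Fourier modes. Here $\dot p=(\dot U,\dot d,\dot k)$ belongs to mode $0$ and $\dot\lambda$ belongs to mode $1$.

Consider mode $0$. For $p$ near $p_*$, let $Y_p$ and $\Omega_p$ be as in Section~\ref{trivial section}, and let
\[
\bu_p=\big(0,\ (Y_p-Y_*)|_{[0,1]},\ 0,\ p,\ 0\big).
\]
This is a trivial flow. The first four components of $\F(\bu_p)$ vanish, and $\mathcal C=(0,(\Omega^2-\Omega_p^2)z^\nu)$. Moreover $\mathfrak a(\bc(\bu_p))=a(U,d)$ whenever $\Omega_p=\Omega$. Let $\dot\bu$ be a kernel element in mode $0$. Then $\dot\bu-\partial_p\bu_p\,\dot p$ has its scalars fixed, and it satisfies
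\[
w=0,\qquad\zeta|_{\Gamma_1}=0,\qquad\mathscr BZ+2\Omega\,(\partial_p\Omega_p\,\dot p)\,(0,z^\nu)=0 .
\]
By Lemma~\ref{gauge}, $Z=0$ and $\partial_p\Omega_p\,\dot p=0$. The scalar equations now show that $\dot p$ also annihilates the differentials of $a$ and $D$. So $\dot p=0$ by \ref{N3}, and $\dot\bu=0$.

In mode $n\ge1$ we have $\dot u=w=\chi(y)\sin nt$, where $\chi$ solves the first two equations of~\eqref{modes} with wave number $nk$. On $\Gamma_1$, the third and fourth components give
\begin{equation}\label{surface}
\dot y=-\big(nUk\chi(d)+\delta_{n1}\dot\lambda\big)\cos nt,\qquad\chi'(d)-n^2U^2k^2\chi(d)=\delta_{n1}Uk\dot\lambda .
\end{equation}
For $n\ge2$, \ref{N1} gives $\chi=0$. For $n=1$, the last component of $\F$ gives $\chi(d)=0$. As $\chi$ is a multiple of the solution of~\eqref{modes}, we get $\chi=0$ and $\dot\lambda=0$. In both cases $\zeta|_{\Gamma_1}=0$, and $Z=0$ by Lemma~\ref{gauge}.

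\medskip\noindent\emph{The bifurcation equation.}
Corollary~\ref{ift} now provides a smooth, locally unique family of zeros $\bu(\epsilon,\tau)$. By \ref{N3} there is a smooth curve $p(\tau)$ through $p_*$ along which $\Omega_p=\Omega$, $a=a_*$ and $D=\tau$. By uniqueness, $\bu(0,\tau)=\bu_{p(\tau)}$.

Shifting $(\mathsf x,\mathsf y,u)$ by $\pi$ in $t$ and reversing the signs of $\lambda$ and $\epsilon$ preserves the zero set of $\F$. By uniqueness again, $\lambda(\epsilon,\tau)$ is odd in $\epsilon$, while $(U,d,k)(\epsilon,\tau)$ is even. Hence $\lambda=\epsilon\,\lambda_1(\epsilon,\tau)$ with $\lambda_1$ smooth and even in $\epsilon$.

The derivative $\partial_\epsilon\bu(0,\tau)$ solves the linearized problem at the trivial flow $\bu_{p(\tau)}$. That problem is uniquely solvable and decouples into modes. So $\partial_\epsilon\bu(0,\tau)$ lies in mode $1$ and satisfies~\eqref{surface} with $\chi(d)=1$. This gives
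\[
\lambda_1(0,\tau)=\frac{D(p(\tau))}{U(\tau)k(\tau)}=\frac{\tau}{U(\tau)k(\tau)} .
\]
The ordinary implicit function theorem yields a smooth even function $\tau(\epsilon)=O(\epsilon^2)$ with $\lambda_1(\epsilon,\tau(\epsilon))=0$. By Lemma~\ref{equivalence}, $\bu(\epsilon,\tau(\epsilon))$ is a curve of solutions to~\eqref{euler} satisfying (b) or (c). Part (a) follows from the evenness of $(U,d,k)$ and from~\eqref{surface} with $\dot\lambda=0$. \qed

\section{Almost every mode is nondegenerate}\label{generic section}

Theorem~\ref{main} is a consequence of Theorem~\ref{local theorem} and the next result.

\begin{proposition}[Generic nondegeneracy]\label{generic}
For almost every $(U,d)\in\Par$, every mode is nondegenerate.
\end{proposition}

The functions involved are analytic, so the main task is to show that certain of them do not vanish identically. We do this in two limiting regimes.

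\subsection{Supersonic flow}

\begin{lemma}[Shallow limit]\label{shallow}
For each $j\ge1$, condition \ref{N3} holds almost everywhere in $\Par_0$. For $i,j\ge1$ and $n\ge2$, the function $k_i-nk_j$ does not vanish identically.
\end{lemma}

\begin{proof}
Take $\nu=0$ and $n=1$ in~\eqref{liouville}, and put $\Psi=v'-rv$. Then $\Psi'+r\Psi=-\omega^2v$, and~\eqref{liouville} is equivalent to
\begin{equation}\label{SL}
-\Psi''+W\Psi=\omega^2\Psi,\qquad\Psi(0)=0,\qquad\Psi'(1)+b\Psi(1)=0,
\end{equation}
where $W=r^2-r'$ and $b=r(1)+m(d)Y'(1)/U^2$. Writing $\langle W\rangle=\int_0^1W\,dz$, we have from~\eqref{def a} that
\[
a=b+\tfrac12\langle W\rangle .
\]

Fix $\theta=1-U^{-2}\in(0,1)$ and let $d\to0$. All the quantities below extend analytically in $(\theta,d)$ to $d=0$, so their expansions may be differentiated. Set
\[
\tilde m=\frac m{U^2}=c_0^{-2}-1+\theta,\qquad L=\tfrac12\partial_y\log\big(\rho_0\tilde m^{1/2}\big)=-\frac1{2c_0^2}+\frac{\gamma-1}{4c_0^4\tilde m}.
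\]
We have $Y'=(T/U)\tilde m^{-1/2}$, with $T/U=d\sqrt\theta+O(d^2)$. Also
\[
r=Y'L,\qquad W=Y'^2\Big(L^2-L_y+\frac{L\tilde m_y}{2\tilde m}\Big).
\]
Since $c_0=1$ and $\tilde m=\theta$ at $y=d$, it follows that
\[
b=b_1d+O(d^2),\qquad\langle W\rangle=W_0d^2+O(d^3),\qquad W-\langle W\rangle=W_1d^3(z-\tfrac12)+O(d^4).
\]
Here
\[
b_1=\theta-\frac12+\frac{\gamma-1}{4\theta},
\]
and $W_0,W_1$ are polynomials in $1/\theta$. The constant term of $W_0$ is $\frac14+\frac{\gamma-1}2=\frac{2\gamma-1}4$.

For small $d$, the $j$-th eigenvalue of~\eqref{SL} is $\omega_j^2=(k_jT)^2$. Let $\kappa=(j-\frac12)\pi$. With $W=0$, the $j$-th eigenvalue $\Lambda(b)$ solves $\sqrt\Lambda\cot\sqrt\Lambda=-b$, so
\[
\Lambda(b)=\kappa^2+2b-b^2/\kappa^2+O(b^3).
\]
Since $\int_0^1(2z-1)\sin^2\kappa z\,dz=1/(2\kappa^2)$, first-order perturbation theory gives
\begin{equation}\label{omega expansion}
\omega_j^2=\langle W\rangle+\Lambda(b)+\frac{W_1d^3}{2\kappa^2}+O(d^4)=\Lambda(a)+\frac{Q(\theta)\,d^3}{\kappa^2}+O(d^4),
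\end{equation}
where $Q=b_1W_0+\frac12W_1$. As $a=b_1d+O(d^2)$, we obtain
\[
\frac{\partial(a,\omega_j^2)}{\partial(\theta,d)}=\kappa^{-2}\big(3b_1'Q-b_1Q'\big)d^3+O(d^4).
\]
The rational function $3b_1'Q-b_1Q'$ is asymptotic to $(\gamma-\frac12)\theta$ as $\theta\to\infty$. It therefore does not vanish identically on $(0,1)$. The Jacobian is analytic on the connected set $\Par_0$, so it is nonzero almost everywhere.

Finally,~\eqref{omega expansion} gives $\omega_j^2=\kappa^2+2b_1d+O(d^2)$, with $b_1$ independent of $j$. If $k_i\equiv nk_j$, then $b_1\equiv n^2b_1$, which is false.
\end{proof}

\subsection{Transonic flow}

\begin{lemma}[Deep sonic line]\label{deep}
Let $\gamma>1$. For each $j\ge0$, condition \ref{N3} holds almost everywhere in the part of $\Par_1$ where $k_j$ is defined.
\end{lemma}

\begin{proof}
In $\Par_1$, the numbers $T$ and $a$ involve only the layer above the sonic level, so they depend on $U$ alone. Up to sign, the Jacobian is $a'(U)\,T\,\partial_dk_j$.

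Regard $\chi$ as a function $\hat\chi(s;k)$ of the depth $s=d-y$, determined by $\hat\chi(0)=1$ and $\hat\chi_s(0)=-U^2k^2$. This function does not depend on $d$, and $\hat\chi_s(d;k_j(U,d))=0$. If $\partial_dk_j=0$ at some point, then $\hat\chi_{ss}=0$ at the bed. But $\hat\chi_{ss}=-k^2m\hat\chi\ne0$ there. So $\partial_dk_j$ never vanishes.

It remains to show that the analytic function $a\colon(1,\infty)\to\mathbb R$ is not constant. For $z\in[0,1]$ put $\varsigma=c_0/U\in[1/U,1]$, and let $S(\varsigma)=\int_\varsigma^1\sqrt{1-s^2}\,ds$. Then $z^{3/2}=S(\varsigma)/S(1/U)$. The function $S^{2/3}$ is smooth on $[0,1]$ with nonvanishing derivative. So, uniformly for $U\ge2$, $\varsigma(z)$ is bounded in each $C^s$ and $|\varsigma_z|$ is bounded below.

Let $\alpha=\frac2{\gamma-1}-1>-1$. Then $Y'=(\alpha+1)U^2\varsigma|\varsigma_z|$, and $\mu$ is a constant multiple of $\varsigma^\alpha/|\varsigma_z|$. Hence
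\[
V=\tfrac14\alpha(\alpha-2)\,\varsigma_z^2\,\varsigma^{-2}+O(\varsigma^{-1}),\qquad\Omega^2\beta=(\alpha+1)\,|\varsigma_z(1)|\,U+O(1).
\]
Also $\int_0^1\varsigma_z^2\varsigma^{-2}z^{-1/2}\,dz=|\varsigma_z(1)|U+O(\log U)$. Inserting these in~\eqref{def a} gives
\[
a=\tfrac18(\alpha+2)(\alpha+4)\,|\varsigma_z(1)|\,U+O(\log U),
\]
which tends to infinity with $U$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Proposition~\ref{generic}]
There are countably many modes, so we may fix $j$. Condition \ref{N3} holds almost everywhere by Lemmas~\ref{shallow} and~\ref{deep}.

For \ref{N1} it suffices to show, for each $i>j$ and $n\ge2$, that the analytic function $k_i-nk_j$ is not identically zero on its connected domain. When $j\ge1$ the domain is $\Par$, and this is part of Lemma~\ref{shallow}. When $j=0$ the domain is $\mathcal G$. Let $(U,d)$ tend to a point of $\Par\cap\partial\mathcal G$. Then $k_0\to0$, since $k_0<k_1$ is bounded and a positive limit would be a zero of $\mathsf E_0$ at a point outside $\mathcal G$. Meanwhile $k_i$ has a positive limit.

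For \ref{N2}, regard $(\omega,a)\in(0,\infty)\times\mathbb R$ as independent variables. The first condition holds for almost every $\omega$. For the second, fix $a$ and write
\[
|n\Omega\cos\Theta_n+a\sin\Theta_n|=\sqrt{n^2\Omega^2+a^2}\;\Big|\cos\Big(\Theta_n-\arctan\frac a{n\Omega}\Big)\Big| .
\]
On a compact interval of $\omega$, the phase has derivative $n+O(1/n)$. So the set where this quantity is less than $n^{-1/4}$ has measure $O(n^{-5/4})$. By the Borel--Cantelli lemma and Fubini's theorem, \ref{N2} fails only on a null set of $(\omega,a)$. Where \ref{N3} holds, the map $(U,d)\mapsto(\omega,a)$ is a local diffeomorphism, so the preimage of this set is null as well.
\end{proof}

Together with Theorem~\ref{local theorem}, this proves Theorem~\ref{main}.

\end{document}
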